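\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.8cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\one}{\mathbf 1}
\newcommand{\e}{\mathbf e}
\newcommand{\kA}{\mathsf A}
\newcommand{\kB}{\mathsf B}
\newcommand{\kC}{\mathsf C}
\newcommand{\kF}{\mathsf F}
\newcommand{\kL}{\mathsf L}
\newcommand{\kR}{\mathsf R}
\newcommand{\cA}{\mathcal A}
\newcommand{\cF}{\mathcal F}
\newcommand{\cK}{\mathcal K}
\newcommand{\cR}{\mathcal R}
\newcommand{\err}{\operatorname{err}}

\title{Balancedness and coboundaries for aperiodic matching rules}
\author{Claude}
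\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
This paper deals with balancedness for tilings defined by matching rules. A set of Wang tiles is balanced if, in every finite region tiled according to the rules, the number of occurrences of each pattern differs from its expected value by at most a constant times the size of the boundary. This is the strict boundary condition of Mi\k{e}kisz, and it has been asked whether aperiodic matching rules in dimension two or three can satisfy it. We construct such rules in every dimension $d\geq2$. They are self-similar, and every locally constant function on their tiling space is a constant plus a locally constant coboundary. We deduce that some nearest-neighbour lattice gas has a unique, aperiodic ground state which is unchanged by all small perturbations, including many-body perturbations of infinite range, under an optimal decay condition. In particular, the generic periodicity of ground states fails in every dimension $d\geq 2$.
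\end{abstract}

\section{Introduction}\label{sec:intro}

Balancedness expresses that patterns are spread as evenly as possible. For an infinite word, it asks that the number of occurrences of a factor in a window stay within bounded distance of its expected value. In higher dimension, the error must be allowed to grow with the boundary of the window. In combinatorial terms, let $\tau$ be a finite set of Wang tiles in dimension $d$, that is, of unit cubes with coloured faces. A tiling $y$ of a finite set $\Omega\subset\Z^d$ is \emph{admissible} if adjacent tiles agree on their common face. We say that $\tau$ is \emph{balanced} on a finite pattern $q$ if there are constants $\mu_q$ and $C_q$ such that
\begin{equation}\label{eq:sbc}
\bigl|\,|y|_q-\mu_q|\Omega|\,\bigr|\leq C_q\,|\partial\Omega|
\end{equation}
for every finite $\Omega$ and every admissible tiling $y$ of $\Omega$. Here $|y|_q$ is the number of occurrences of $q$ in $y$. The region may have any number of holes, and $y$ need not extend to a tiling of the whole space.

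This notion comes from the statistical mechanics of quasicrystals. A tile set defines a lattice gas in which every mismatch costs one unit of energy, and an aperiodic tile set gives a gas without periodic ground states. Such a gas may be fragile. Mi\k{e}kisz and Radin \cite{MR86} observed that an arbitrarily small chemical potential can destroy its ground state. Mi\k{e}kisz \cite{Mie97} then introduced \eqref{eq:sbc}, under the name of \emph{strict boundary condition}, as a criterion for stability under perturbations of finite range. He also built models that resist small perturbations of their two-body potentials.

The problem of finding aperiodic matching rules, in dimension two or three, that satisfy \eqref{eq:sbc} for all patterns is recorded by Sadun in the problem list \cite[Section~2.6.2]{ADG16}. He announces there a three-dimensional example which is balanced on single tiles. In dimension two, he states even this weaker property as an open problem, the known rules having discrepancy of order $|\partial\Omega|\log|\partial\Omega|$.

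Errors of the order of the boundary are known for many substitution tilings \cite{Sol14} and cut-and-project sets \cite{HKW14}, but these results concern perfect tilings and not all admissible ones. In dimension one, the strict boundary condition has been studied for interactions of infinite range \cite{EKM20,GM24}; see also \cite{EPS26} for recent work on words that are balanced on all factors. A related question arises in ergodic optimization. Contreras \cite{Con16} proved that a generic Lipschitz potential on a one-dimensional one-sided full shift has a periodic ground state. Gonschorowski, Quas and Siefken \cite{GQS21} showed that one-dimensional subshifts of finite type are stable under small perturbations of their penalty function, whereas the Robinson tiling is not. We know of no earlier aperiodic tile set that is balanced on all patterns.

\bigskip

In this paper we construct such a tile set in every dimension $d\geq2$. We start from the method of Berth\'e and Cecchi Bernales \cite{BC19}. They treat balancedness on a factor as the statement that its centred indicator function is a coboundary, reduce factors to letters for dendric words, and, for substitutions with rational frequencies, test the coboundary property on the sums of this function over towers. They use the test to detect imbalance. We use it in the other direction, and design the towers so that all these sums vanish. The resulting coboundaries are locally constant, so they also control admissible tilings that do not extend. The link between cohomology and pattern counts up to boundary terms is also the subject of Sadun's exact regularity \cite{Sad11}.

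Our main results are the following. We write $X_\tau$ for the set of admissible tilings of $\Z^d$, and $h(x)$ for the number of mismatches between the tile $x_0$ and its $d$ neighbours in the positive directions.

\begin{theorem}\label{theo:balance}
For every $d\geq2$, there are a set $\tau$ of Wang tiles in dimension $d$ and a constant $C$ with the following properties.
\begin{enumerate}
\item The subshift $X_\tau$ is non-empty, minimal and uniquely ergodic, and none of its elements has a non-zero period.
\item Let $q$ be a pattern supported in $[0,r)^d$ and let $\mu_q$ be its frequency in $X_\tau$. For every finite $\Omega\subset\Z^d$ and every admissible $y\colon\Omega\to\tau$,
\[
\bigl|\,|y|_q-\mu_q|\Omega|\,\bigr|\leq C\,r^d\,|\partial\Omega|.
\]
\end{enumerate}
\end{theorem}

\begin{theorem}\label{theo:stable}
The set $\tau$ and the constant $C$ can be chosen so that the following also holds. Let $\mu$ be the invariant measure of $X_\tau$. Let $f=\sum_{r\geq1}f_r$, where $f_r\colon\tau^{\Z^d}\to\R$ depends only on the coordinates in $[0,r)^d$, and suppose that
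\[
\sum_{r\geq1}r^d\,\|f_r\|_\infty\leq\frac1{4C}.
\]
\begin{enumerate}
\item If $y$ differs from some $x\in X_\tau$ at finitely many sites, then its energy relative to $x$, for the potential $h+f$, is at least half the number of its mismatches.
\item Every invariant probability measure $\nu$ on $\tau^{\Z^d}$ satisfies $\nu(h+f)\geq\mu(h+f)+\frac12\nu(h)$. Hence $\mu$ is the unique ground state of $h+f$.
\end{enumerate}
\end{theorem}

The weight $r^d$ cannot be replaced by any weight that is $o(r^d)$ (Example~\ref{ex:sharp}).

\begin{corollary}\label{cor:open}
For every $d\geq2$, there is a full shift over $\Z^d$ and a non-empty open set of Lipschitz potentials on it which all have the same unique ground state. The support of this ground state contains no periodic point.
\end{corollary}

Our tiles simulate themselves, in the spirit of the fixed-point tile sets of Durand, Romashchenko and Shen \cite{DRS12}, but no Turing machine is involved. As in \cite{Oll08,FO10}, the rule obeyed by a block is read off the tile of this block which has the corresponding position. We also borrow the long code of Bellare, Goldreich and Sudan \cite{BGS98}, because of its symmetry. The proofs are self-contained.

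The paper is organized as follows. Section~\ref{sec:def} contains the definitions. In Section~\ref{sec:criterion}, we use towers and coboundaries to give a criterion for a self-similar tile set to be balanced. In Section~\ref{sec:construction}, we construct a tile set that meets the criterion. Examples are discussed in Section~\ref{subsec:examples}.

\section{Basic definitions}\label{sec:def}

\subsection{Tiles and subshifts}

Intervals denote intervals of integers, $\e_1,\dots,\e_d$ is the canonical basis of $\Z^d$, and $\Z_N=\Z/N\Z$ is identified with $[0,N)$. A \emph{box} is a product of intervals. The boundary $\partial\Omega$ of $\Omega\subset\Z^d$ is the set of sites of $\Omega$ having a nearest neighbour outside $\Omega$. We write $\one(\cdot)$ for the truth value, $0$ or $1$, of a statement.

\medskip

{\bf Patterns.} A \emph{tile set} is a non-empty finite set $\tau$ whose elements have a lower and an upper colour for each axis $a\in\{1,\dots,d\}$. The pair $(t,t')$ \emph{matches along $a$} if the upper colour of $t$ is the lower colour of $t'$ for this axis. A \emph{pattern} is a map $y\colon\Omega\to\tau$, with $\Omega\subset\Z^d$ non-empty. It is \emph{admissible} if $(y_n,y_{n+\e_a})$ matches along $a$ whenever both sites are in $\Omega$. For a pattern $q$ with support $\Omega'$, the number $|y|_q$ counts the $n\in\Z^d$ such that $n+\Omega'\subset\Omega$ and $y_{n+z}=q_z$ for all $z\in\Omega'$.

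\medskip

{\bf Subshifts.} The shift acts by $(T^nx)_z=x_{z+n}$. The set $X_\tau$ of admissible elements of $\tau^{\Z^d}$ is a subshift of finite type. A function on $\tau^{\Z^d}$ has \emph{range $r$} if it depends only on the coordinates in $[0,r)^d$. We also evaluate it on patterns whose support contains this cube. Every locally constant function is a translate of a function of finite range.

\subsection{Balancedness and substitutions}\label{subsec:subs}

Let $N\geq2$. Suppose that each tile has a \emph{position} in $\Z_N^d$, and that the position of $t'$ is that of $t$ plus $\e_a$ whenever $(t,t')$ matches along $a$. A \emph{block} is an admissible pattern on $[0,N)^d$ whose tile at $p$ has position $p$, for every $p$. Two blocks match along $a$ if they form an admissible pattern when the second is translated by $N\e_a$.

We say that $\tau$ is \emph{self-similar} if there is a bijection $\sigma$ from $\tau$ onto the set of blocks such that, for every $a$, the pair $(\sigma(t),\sigma(t'))$ matches along $a$ if and only if $(t,t')$ does. The substitution $\sigma$ then acts on patterns, and $\sigma(y)$ is admissible if and only if $y$ is. All the patterns $\sigma^k(t)$ are thus admissible, and $X_\tau\neq\emptyset$ by compactness.

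We say that $\sigma$ \emph{forces the border} if, for every admissible pattern $y$ on $\{0,1\}^d$, the restriction of $\sigma(y)$ to $[0,N]^d$ depends only on $y_0$. This is a one-sided form of a notion due to Kellendonk \cite{Kel95}. Lastly, the transpose of the substitution matrix acts on functions $f\colon\tau\to\R$ by
\[
(Sf)(t)=\sum_{p\in[0,N)^d}f\bigl(\sigma(t)_p\bigr).
\]
We say that $\sigma$ is \emph{uniform of order $j$} if $S^jf$ is constant for every $f$. This means that the number of occurrences of each tile in $\sigma^j(t)$ does not depend on $t$.

\begin{example}
The last two notions make sense for substitutions on words. The Thue--Morse substitution $0\mapsto01$, $1\mapsto10$ is uniform of order $1$, but it does not force the border. It is balanced on letters and on no longer factor \cite[Section~4.2]{BC19}. Uniformity alone is therefore not enough for our purpose.
\end{example}

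\subsection{Coboundaries and ground states}

A \emph{local coboundary} is a finite sum of functions $g\circ T^n-g$, with $n\in\Z^d$ and $g$ locally constant on $\tau^{\Z^d}$. If $b$ is a local coboundary, then $\nu(b)=0$ for every invariant probability measure $\nu$. Moreover, by telescoping,
\begin{equation}\label{eq:tele}
\sum_{n\in\Z^d}\bigl(b(T^ny)-b(T^nx)\bigr)=0
\end{equation}
whenever $x$ and $y$ differ at finitely many sites.

A \emph{ground state} of a continuous potential $\varphi\colon\tau^{\Z^d}\to\R$ is an invariant probability measure that minimizes $\nu(\varphi)$. If $x$ and $y$ differ at finitely many sites, the \emph{energy of $y$ relative to $x$} is $\sum_n(\varphi(T^ny)-\varphi(T^nx))$. For the potentials of Theorem~\ref{theo:stable} this sum converges absolutely, since changing one site affects at most $r^d$ translates of $f_r$. Lipschitz potentials are taken with respect to the distance $\theta^{\min\{|n|_\infty\,:\,x_n\neq y_n\}}$, for any fixed $\theta\in(0,1)$, with the norm $\|\varphi\|_\infty+\operatorname{Lip}(\varphi)$.

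\section{Balancedness of self-similar tile sets}\label{sec:criterion}

Throughout this section, $\tau$ is self-similar, and its substitution $\sigma$ forces the border and is uniform of order $j$. We show that the conclusions of Theorems~\ref{theo:balance} and~\ref{theo:stable} then hold with
\[
C=(5N^{j+2})^d .
\]

\subsection{Towers}

We first check that admissible patterns can be desubstituted.

\begin{lemma}\label{lem:rec}
Let $x$ be an admissible pattern on a box $Q$, and let $k\geq0$. There is a coset of $N^k\Z^d$ with the following property. A cube $n+[0,N^k)^d\subset Q$ carries a pattern of the form $\sigma^k(t)$ if and only if $n$ is in this coset. The tiles $t$ obtained in this way form an admissible pattern.
\end{lemma}

\begin{proof}
The case $k=0$ is trivial. Assume the statement for $k$. Since $Q$ is connected, there is $o\in\Z^d$ such that $x_n$ has position $n-o$ for all $n\in Q$. The cubes $n+[0,N)^d\subset Q$ with $n\in o+N\Z^d$ carry blocks. If there is no such cube, any coset will do. Otherwise, the restriction of $x$ to their union is a translate of $\sigma(x')$, where $x'$ is an admissible pattern on a box. An occurrence of $\sigma^{k+1}(t)$ in $x$ starts with a tile of position $0$. As $\sigma$ is injective, these occurrences correspond exactly to those of $\sigma^k(t)$ in $x'$. We conclude by applying the induction hypothesis to $x'$.
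\end{proof}

The next lemma passes from letters to arbitrary patterns. Given $r\geq1$, let $k\geq1$ be the least integer with $N^{k-1}\geq r$, and set $L=N^{k+j}$. Then $r\leq L\leq N^{j+2}r$, and so
\begin{equation}\label{eq:L}
(4L+1)^d\leq Cr^d .
\end{equation}

\begin{lemma}\label{lem:sum}
Let $f$ have range $r$. There is a number $\bar f$ such that, for every admissible pattern $y$ on $\{0,1\}^d$,
\[
\sum_{n\in[0,L)^d}f\bigl(T^n\sigma^{k+j}(y)\bigr)=L^d\bar f .
\]
\end{lemma}

\begin{proof}
Let $y'$ be admissible on $\{0,1\}^d$. The tile $y'_0$ determines $\sigma(y')$ on $[0,N]^d$, hence it determines $\sigma^k(y')$ on $[0,N^k+N^{k-1})^d$. Since $r\leq N^{k-1}$, there is a function $f'\colon\tau\to\R$ such that
\[
\sum_{n\in[0,N^k)^d}f\bigl(T^n\sigma^k(y')\bigr)=f'(y'_0)
\]
for all such $y'$. Apply this to the restrictions of $\sigma^j(y)$ to the cubes $p+\{0,1\}^d$, for $p\in[0,N^j)^d$. The sum in the statement is then equal to $(S^jf')(y_0)$, which does not depend on $y_0$.
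\end{proof}

We now define towers in an arbitrary configuration $x\in\tau^{\Z^d}$. Call $n$ a \emph{base point} of $x$ if $x$ is admissible on $n+[-L,2L)^d$ and if the cube $n+[0,L)^d$ carries a pattern $\sigma^{k+j}(t)$. This last cube is then called a \emph{tower} of $x$.

\begin{lemma}\label{lem:towers}
Let $x\in\tau^{\Z^d}$ and let $f$ have range $r$.
\begin{enumerate}
\item The towers of $x$ are pairwise disjoint.
\item If $x$ is admissible on $z+[-2L,2L]^d$, then $z$ lies in a tower whose base point $n$ satisfies $n+[-L,2L)^d\subset z+[-2L,2L]^d$.
\item The sum of $f(T^zx)-\bar f$ over the sites $z$ of any tower is zero.
\end{enumerate}
\end{lemma}

\begin{proof}
If the towers based at $n$ and $n'$ meet, both lie in $n+[-L,2L)^d$. By Lemma~\ref{lem:rec}, $n-n'\in L\Z^d$, so $n=n'$. For the second assertion, apply Lemma~\ref{lem:rec} to $z+[-2L,2L]^d$ and take the point $n$ of the coset with $z\in n+[0,L)^d$. Finally, if $n$ is a base point, Lemma~\ref{lem:rec} shows that $n+[0,2L)^d$ carries $\sigma^{k+j}(y)$ for some admissible $y$ on $\{0,1\}^d$. The third assertion thus follows from Lemma~\ref{lem:sum}.
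\end{proof}

\subsection{A criterion for balancedness}

The following decomposition holds on the full shift. Its error term vanishes on $X_\tau$.

\begin{proposition}\label{prop:cob}
Let $f$ have range $r$. Then $f=\bar f+b+\err$, where $b$ is a local coboundary and
\[
|\err(x)|\leq2\|f\|_\infty\sum_{|n|_\infty\leq2L}h(T^nx)\qquad\text{for all }x\in\tau^{\Z^d}.
\]
\end{proposition}

\begin{proof}
For $n\in[0,L)^d$, define the locally constant function
\[
g_n(x)=\bigl(f(T^nx)-\bar f\bigr)\,\one(0\text{ is a base point of }x).
\]
By the third assertion of Lemma~\ref{lem:towers}, $\sum_ng_n=0$. Hence $b=\sum_ng_n\circ T^{-n}=\sum_n(g_n\circ T^{-n}-g_n)$ is a local coboundary. Since the towers are disjoint, $b(x)$ equals $f(x)-\bar f$ if $0$ lies in a tower of $x$, and equals $0$ otherwise. In the latter case, $x$ has a mismatch in $[-2L,2L]^d$. It remains to note that $|\bar f|\leq\|f\|_\infty$.
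\end{proof}

\begin{proposition}\label{prop:criterion}
The conclusions of Theorems~\ref{theo:balance} and~\ref{theo:stable} hold for $\tau$ and $C$.
\end{proposition}

\begin{proof}
We already know that $X_\tau\neq\emptyset$. By Lemma~\ref{lem:rec}, a period of an element of $X_\tau$ lies in $N^k\Z^d$ for every $k$, so it is zero. By Proposition~\ref{prop:cob}, every invariant probability measure on $X_\tau$ gives the integral $\bar f$ to a function $f$ of finite range. There is thus only one such measure $\mu$, and $\bar f=\mu(f)$.

Let $q$ be supported in $[0,r)^d$, and let $f$ be the indicator function of an occurrence of $q$ at the origin. Every tower contains exactly $L^d\mu_q$ sites at which $q$ occurs, and the towers of an element of $X_\tau$ cover $\Z^d$. So, if $q$ occurs in one element of $X_\tau$, it occurs in all of them. This proves minimality.

Now let $y$ be admissible on $\Omega$, and extend it arbitrarily to $x\in\tau^{\Z^d}$. Let $\Omega^\circ$ be the union of the towers of $x$ whose base point $n$ satisfies $n+[-L,2L)^d\subset\Omega$. The number of occurrences of $q$ in $y$ at sites of $\Omega^\circ$ is exactly $\mu_q|\Omega^\circ|$. Let $z\notin\Omega^\circ$ be either a site of $\Omega$, or a site at which $q$ occurs in $y$. The cube $z+[-2L,2L]^d$ meets $\Omega$, and it is not contained in $\Omega$ by Lemma~\ref{lem:towers}. Hence it meets $\partial\Omega$. By \eqref{eq:L}, there are at most $Cr^d|\partial\Omega|$ such sites $z$. Both $|y|_q-\mu_q|\Omega^\circ|$ and $\mu_q|\Omega\setminus\Omega^\circ|$ therefore lie between $0$ and $Cr^d|\partial\Omega|$. Subtracting them gives the inequality of Theorem~\ref{theo:balance}.

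We turn to Theorem~\ref{theo:stable}. Let $x\in X_\tau$, and let $y$ differ from $x$ at finitely many sites. The number of mismatches of $y$ is $H=\sum_nh(T^ny)$. Proposition~\ref{prop:cob}, together with \eqref{eq:tele} and \eqref{eq:L}, gives
\[
\Bigl|\sum_n\bigl(f_r(T^ny)-f_r(T^nx)\bigr)\Bigr|\leq2Cr^d\|f_r\|_\infty H .
\]
Integrating the same decomposition against an invariant probability measure $\nu$ gives
\[
|\nu(f_r)-\mu(f_r)|\leq2Cr^d\|f_r\|_\infty\,\nu(h).
\]
The two inequalities of the theorem follow by summing over $r$, since $h$ vanishes on $X_\tau$. A ground state $\nu$ must then satisfy $\nu(h)=0$. It is thus supported on $X_\tau$, and $\nu=\mu$.
\end{proof}

\section{A uniform self-similar tile set}\label{sec:construction}

We fix $d\geq2$ and construct a self-similar tile set whose substitution forces the border and is uniform of order $4$.

Let us describe the idea for $d=2$. A tile consists of a position $p$ and two values $v_1,v_2$. Inside a block, $v_1$ is constant along columns and $v_2$ is constant along rows, except on the frame formed by column $0$ and row $0$. A \emph{label} at each crossing imposes a relation between the column and the row. The lines of kind $\kA$ store the position of the simulated tile and look up its label. The lines of kind $\kB$ store its two values. The lines of kind $\kC$ transmit them to the neighbouring blocks.

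Uniformity comes from two features. Each line depends either on the simulated position alone, or on one simulated value together with a bounded amount of information on the position. Moreover, the values are stored in a code whose words all have the same statistics.

For $d\geq3$, column $i$ is the hyperplane $p_1=i$ and row $i$ is the hyperplane $p_2=i$. We still call them lines. Throughout, $a$ ranges over $\{1,\dots,d\}$ and $m$ over $\{1,2\}$.

\subsection{Values and types}\label{subsec:types}

Nothing in this subsection depends on the size $N$ of the blocks, which is chosen afterwards.

\medskip

{\bf Types.} The set of \emph{kinds} is $\cK=\{\kF,\kL,\kR,\kA,\kB,\kC_1,\dots,\kC_d\}$. Set
\[
D=\{0,1\}^2,\qquad E=\{-1,0,1\}\times\{0,1\},\qquad \Lambda=(E\times E\times\cK)^d .
\]
We write elements of $\Lambda$ as $\lambda=(\xi_a,\xi'_a,\kappa_a)_a$. For an integer $\ell\geq1$, define
\[
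G_0=\{\text{subsets of }D\times D\}\sqcup\{1,\dots,\ell\},\qquad
G_1=\{\text{subsets of }\Lambda\times\Lambda\}\times G_0^3 .
\]
The set of \emph{labels} is $G=G_0\sqcup G_1$, and the set of \emph{types} is $\Gamma=G\times\cK^d$. The cardinality of $\Gamma$ is a polynomial in $\ell$. We can thus fix $\ell$ and an injection $\Gamma\to\{0,1\}^\ell$, and speak of the $\ell$ bits of a type.

\medskip

{\bf Values.} Let $V_\kF,V_\kL,V_\kR$ be singletons, let $V_\kA=G\times\Lambda$, and let $V_\kB,V_{\kC_1},\dots,V_{\kC_d}$ be copies of $D$. Let $V$ be their disjoint union, so that an element of $V$ determines its kind. The type \emph{read in} $(g,\lambda)\in V_\kA$ is $(g,\kappa_1,\dots,\kappa_d)$, where the $\kappa_a$ are those of $\lambda$. The set of \emph{signals} is $\Sigma=E^d\sqcup\{0,1\}$, and the set of \emph{values} is $K=V\sqcup\Sigma\sqcup\{\bot\}$. We define maps $\pi_a^\pm\colon K\to K$ as follows.
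\begin{itemize}
\item If $v=(g,\lambda)\in V_\kA$, then $\pi_a^-(v)=(\xi_1,\dots,\xi_d)$, and $\pi_a^+(v)$ is the same tuple with $\xi_a$ replaced by $\xi'_a$.
\item If $v\in V_{\kC_a}$, then $\pi_a^-(v)$ is the first bit of $v$ and $\pi_a^+(v)$ is its second bit.
\item For every other $v\in V$, $\pi_a^\pm(v)$ is the signal $0$.
\item If $v\in\Sigma\cup\{\bot\}$, then $\pi_a^\pm(v)=\bot$.
\end{itemize}
For a type $\gamma=(g,\kappa_1,\dots,\kappa_d)$ and $v\in K$, set
\[
w_a^-(\gamma,v)=\begin{cases}\pi_a^-(v)&\text{if }\kappa_a=\kL,\\ v&\text{otherwise,}\end{cases}
\qquad
w_a^+(\gamma,v)=\begin{cases}\pi_a^+(v)&\text{if }\kappa_a=\kR,\\ v&\text{otherwise.}\end{cases}
\]

{\bf Relations.} With $\gamma=(g,\kappa_1,\dots,\kappa_d)$ we associate the set $\cR_\gamma$ of pairs $(v_1,v_2)\in K^2$ that satisfy the two following conditions.
\begin{itemize}
\item[(R1)] The value $v_m$ belongs to $V_{\kappa_m}$, to $\Sigma$, or to $\{\bot\}$, according to whether the number of axes $a\neq m$ with $\kappa_a=\kF$ is zero, one, or at least two.
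\item[(R2)] If no $\kappa_a$ is equal to $\kF$, then the following hold.
\begin{itemize}
\item[(a)] If $\kappa_1,\kappa_2\in\{\kB,\kC_1,\dots,\kC_d\}$ and $g\subset D\times D$, then $(v_1,v_2)\in g$.
\item[(b)] If $(\kappa_1,\kappa_2)=(\kB,\kA)$ and $g\in\{1,\dots,\ell\}$, then the first bit of $v_1$ is the $g$th bit of the type read in $v_2$.
\item[(c)] If $\kappa_1=\kappa_2=\kA$ and $g=(\rho,g_{10},g_{01},g_{11})\in G_1$, then $v_1=(g',\lambda^1)$ and $v_2=(g',\lambda^2)$ for some $g'\in G$ and some $(\lambda^1,\lambda^2)\in\rho$. If moreover the entry $\xi_1$ of $\lambda^1$ is $(0,\varepsilon_1)$ and the entry $\xi_2$ of $\lambda^2$ is $(0,\varepsilon_2)$, then $g'=g_{\varepsilon_1\varepsilon_2}$, where $g_{00}$ stands for $g$ itself.
\end{itemize}
\end{itemize}

Finally, let $U=\Gamma\times K$. For $c\in K$ and $1\leq b\leq\ell$, we single out the following maps from $U$ to $D$, whose argument is $u=(\gamma,v)$:
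\begin{gather*}
\psi_{a,c}(u)=\bigl(\one(w_a^-(u)=c),\ \one(w_a^+(u)=c)\bigr),\qquad
\beta_b(u)=(b\text{th bit of }\gamma,\ 0),\\
\delta_c(u)=\bigl(\one(v=c),0\bigr),\qquad
\chi_c(u)=\bigl(\one((c,v)\notin\cR_\gamma),0\bigr),\qquad
\bar\chi_c(u)=\bigl(\one((c,v)\in\cR_\gamma),0\bigr).
\end{gather*}

\subsection{The tiles}

Let $M=3+2\cdot4^{|U|}+(d+1)|K|+\ell$ and $N=2M$.

\medskip

{\bf Lines.} We give a kind $\kappa(i)$ to each $i\in\Z_N$. The indices $0$, $1$ and $N-1$ have kinds $\kF$, $\kL$ and $\kR$, respectively. The indices in $\cA=\{2,\dots,M+1\}$ have kind $\kA$. The $M-3$ other indices are distributed as follows:
\begin{itemize}
\item one index $B(m,\phi)$, of kind $\kB$, for each $m$ and each map $\phi\colon U\to D$;
\item one index $C(a,c)$, of kind $\kC_a$, for each $a$ and each $c\in K$;
\item the remaining indices, which have kind $\kB$ and are called \emph{spare}. Among them we choose distinct indices $Z(c)$, for $c\in K$.
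\end{itemize}
Each $s\in\Z_N$ is uniquely written as $s=\bar s+\varepsilon(s)M$, with $\bar s\in\cA$ and $\varepsilon(s)\in\{0,1\}$. For $i\in\cA$ and $P\in\Z_N^d$, set
\[
\eta_i(s)=\bigl(\operatorname{sgn}(\bar s-i),\varepsilon(s)\bigr)\in E,\qquad
\lambda_i(P)=\bigl(\eta_i(P_a),\eta_i(P_a+1),\kappa(P_a)\bigr)_a\in\Lambda .
\]
Note that the family $(\eta_i(s))_{i\in\cA}$ determines $s$.

\medskip

{\bf Labels.} We give a label $g(i,j)$ to the crossing of column $i$ and row $j$. Outside $\cA^2$, the label is $D\times D$, which imposes nothing, except at the following pairwise distinct crossings.
\begin{itemize}
\item \emph{Code crossings.} The label of $(B(m,\phi),B(m,\phi'))$ is $\{(\phi(u),\phi'(u)):u\in U\}$.
\item \emph{Spare crossings.} For $i$ spare, the label of $(i,i)$ is $\{((0,0),(0,0))\}$.
\item \emph{Links.} The label of $(C(a,c),B(1,\psi_{a,c}))$ and of $(B(2,\psi_{a,c}),C(a,c))$ is the diagonal of $D\times D$.
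\item \emph{Ports.} For $1\leq b\leq\ell$, the label of $(B(m,\beta_b),b+1)$ is $b$. Note that $b+1\in\cA$.
\item \emph{Tests.} The label of $(B(1,\delta_c),B(2,\chi_c))$ and of $(Z(c),B(2,\bar\chi_c))$ is the set of pairs whose first bits are not both equal to $1$.
\end{itemize}
These labels are all in $G_0$. For $(i,j)\in\cA^2$, we can therefore set
\[
g(i,j)=\bigl(\rho_{ij},\,g(i+M,j),\,g(i,j+M),\,g(i+M,j+M)\bigr)\in G_1,
\]
where $\rho_{ij}=\{(\lambda_i(P),\lambda_j(P)):P\in\Z_N^d\}$.

\medskip

{\bf Tiles.} The type of $p\in\Z_N^d$ is $\gamma(p)=(g(p_1,p_2),\kappa(p_1),\dots,\kappa(p_d))$. Our tile set is
\[
\tau=\bigl\{(p,v_1,v_2):p\in\Z_N^d,\ (v_1,v_2)\in\cR_{\gamma(p)}\bigr\}.
\]
It is non-empty, since (R2) is void for $p=0$. The tile $(p,v_1,v_2)$ has position $p$. Its lower and upper colours for the axis $a$ are
\[
\Bigl(p,\ \bigl(w_a^-(\gamma(p),v_m)\bigr)_{m\neq a}\Bigr)
\qquad\text{and}\qquad
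\Bigl(p+\e_a,\ \bigl(w_a^+(\gamma(p),v_m)\bigr)_{m\neq a}\Bigr).
\]

\subsection{Self-similarity}

A \emph{wiring} is a pair of maps $z_1,z_2\colon\Z_N\to V$ with $z_m(i)\in V_{\kappa(i)}$, such that, for all $i,j\neq0$, the pair $(z_1(i),z_2(j))$ satisfies (a), (b) and (c) for the label $g(i,j)$ and the kinds $\kappa(i),\kappa(j)$. We call $z_1(i)$ the value of column $i$, and $z_2(j)$ the value of row $j$.

\begin{lemma}\label{lem:wiring}
Blocks are in bijection with wirings. The tile at $p$ in the block of $(z_1,z_2)$ is $(p,v_1,v_2)$, where
\begin{equation}\label{eq:block}
v_m=\begin{cases}
z_m(p_m)&\text{if no axis $a\neq m$ satisfies $p_a=0$,}\\
\pi_a^-(z_m(p_m))&\text{if $a$ is the only such axis,}\\
\bot&\text{if there are at least two such axes.}
\end{cases}
\end{equation}
The blocks of $(z_1,z_2)$ and $(z'_1,z'_2)$ match along $a$ if and only if
\begin{equation}\label{eq:match}
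\pi_a^+(z_m(i))=\pi_a^-(z'_m(i))\qquad\text{for all $m\neq a$ and all $i\in\Z_N$.}
\end{equation}
\end{lemma}

\begin{proof}
Inside a block, the matching rule along an axis $a\neq m$ says two things about $v_m$. It does not change when $p_a$ runs through $[1,N-1]$, and its value at $p_a=0$ is the image under $\pi_a^-$ of its value at $p_a=1$. Hence $v_m$ is constant on the set of sites with $p_m=i$ and no other zero coordinate. Call this constant $z_m(i)$. Formula \eqref{eq:block} follows, and $(z_1,z_2)$ is a wiring by (R1) and (R2).

Conversely, for any wiring, \eqref{eq:block} satisfies (R1) and (R2). It also satisfies the two requirements above, because $\pi_a^-$ maps $\Sigma\cup\{\bot\}$ to $\bot$.

For two adjacent blocks, the rule for $v_m$ between $p_a=N-1$ and $p_a=0$ is \eqref{eq:match} at the sites with no zero coordinate outside $\{a,m\}$. At the other sites it reads $\bot=\bot$.
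\end{proof}

Let $t=(P,v_1,v_2)\in\tau$, and set $u_m=(\gamma(P),v_m)\in U$. We associate with $t$ the following values, the lines $0$, $1$ and $N-1$ having only one possible value.
\begin{equation}\label{eq:table}
\begin{array}{c|c|c}
i&z_1(i)&z_2(i)\\ \hline
i\in\cA&(g(P_1,P_2),\lambda_i(P))&(g(P_1,P_2),\lambda_i(P))\\
B(m,\phi)&\phi(u_m)&\phi(u_m)\\
C(a,c)&\psi_{a,c}(u_1)&\psi_{a,c}(u_2)\\
\text{spare}&(0,0)&(0,0)
\end{array}
\end{equation}

\begin{lemma}\label{lem:decode}
Table~\eqref{eq:table} defines a bijection from $\tau$ onto the set of wirings.
\end{lemma}

\begin{proof}
We first check that \eqref{eq:table} is a wiring. The code crossings, spare crossings, links and ports are satisfied by construction. At a test, the first bit of the column is $1$ only for the column $B(1,\delta_{v_1})$. The first bit of $\chi_{v_1}(u_2)$ is then $0$, because $(v_1,v_2)\in\cR_{\gamma(P)}$. On $\cA^2$, the first part of (c) is clear. Its second part applies only at the crossing $(\bar P_1,\bar P_2)$. There it requires that $g'$ be the label of $(\bar P_1+\varepsilon(P_1)M,\bar P_2+\varepsilon(P_2)M)=(P_1,P_2)$, which is the case. The map is injective, since the lines of kind $\kA$ determine $P$ and the lines $B(m,\phi)$ determine $u_m$.

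Now consider an arbitrary wiring.

\emph{Lines of kind $\kA$.} By (c), they all carry the same label $g'$. Since $\rho_{ii}$ is contained in the diagonal, column $i$ and row $i$ carry the same element $\lambda^i\in\Lambda$, and $(\lambda^i,\lambda^j)\in\rho_{ij}$ for all $i,j\in\cA$. Fix $a$, and consider the sign in the entry $\xi_a$ of $\lambda^i$. It is non-negative for $i=2$ and non-positive for $i=M+1$. By the definition of $\rho_{i,i+1}$, it cannot jump from $1$ to $-1$. So this entry equals $(0,\varepsilon)$ for some $i_a\in\cA$ and some $\varepsilon$. Set $P_a=i_a+\varepsilon M$.

For every $j\in\cA$, we have $(\lambda^{i_a},\lambda^j)=(\lambda_{i_a}(Q),\lambda_j(Q))$ for some $Q\in\Z_N^d$, and necessarily $Q_a=P_a$. The $a$th component of $\lambda_j(Q)$ depends only on $j$ and $Q_a$. As this holds for every $a$, we obtain $\lambda^j=\lambda_j(P)$ for all $j$. Condition (c) at $(\bar P_1,\bar P_2)$ then gives $g'=g(P_1,P_2)$.

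\emph{Lines $B(m,\phi)$.} Fix $m$. By the diagonal code crossings, column $B(m,\phi)$ and row $B(m,\phi)$ have the same value $\zeta(\phi)\in D$. For any $\phi,\phi'$, there is $u\in U$ with $(\zeta(\phi),\zeta(\phi'))=(\phi(u),\phi'(u))$. For $W\subset U$, let $\omega(W)$ be the first bit of $\zeta((\one_W,0))$. Comparing $(\one_W,\one_{W'})$ with $(\one_W,0)$, with $(\one_{W'},0)$ and with $(\one_{W\cap W'},0)$ gives
\[
\zeta\bigl((\one_W,\one_{W'})\bigr)=\bigl(\omega(W),\omega(W')\bigr),\qquad \omega(W\cap W')=\omega(W)\,\omega(W').
\]
Comparing $(\one_W,0)$ with $(\one_{U\setminus W},0)$ gives $\omega(U\setminus W)=1-\omega(W)$. Thus $\omega$ is an ultrafilter on the finite set $U$. There is therefore $u_m\in U$ such that $\omega(W)=\one_W(u_m)$ for all $W$, and then $\zeta(\phi)=\phi(u_m)$ for all $\phi$.

\emph{Conclusion.} The ports show that the type in $u_m$ has the same bits as $\gamma(P)$, so $u_m=(\gamma(P),v_m)$ for some $v_m\in K$. The test at $(B(1,\delta_{v_1}),B(2,\chi_{v_1}))$ shows that $(v_1,v_2)\in\cR_{\gamma(P)}$. Hence $(P,v_1,v_2)\in\tau$. The links and the spare crossings force the remaining lines to have the values given in \eqref{eq:table}.
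\end{proof}

We let $\sigma(t)$ be the block of the wiring \eqref{eq:table}.

\begin{proposition}\label{prop:self}
The tile set $\tau$ is self-similar, and $\sigma$ forces the border.
\end{proposition}

\begin{proof}
By Lemmas~\ref{lem:wiring} and~\ref{lem:decode}, $\sigma$ is a bijection onto the set of blocks. Let $t=(P,v_1,v_2)$ and $t'=(P',v'_1,v'_2)$, and let us spell out \eqref{eq:match} for $\sigma(t)$ and $\sigma(t')$. There is at least one $m\neq a$. For the indices in $\cA$, the condition says that the coordinates of $P+\e_a$ and of $P'$ have the same images under all the maps $\eta_i$, that is, $P'=P+\e_a$. For the indices $C(a,c)$, with $c\in K$, it says that $w_a^+(\gamma(P),v_m)=w_a^-(\gamma(P'),v'_m)$ for all $m\neq a$. For all other indices it reads $0=0$. So \eqref{eq:match} holds if and only if $(t,t')$ matches along $a$.

Now let $y$ be admissible on $\{0,1\}^d$, and consider the tile $(p,v_1,v_2)$ of $\sigma(y)$ at a site of $[0,N]^d\setminus[0,N)^d$. Its position $p$ has a zero coordinate. If $p_m=0$, then $v_m$ is determined by $p$, by \eqref{eq:block}, since $V_\kF$ is a singleton. If $p_m\neq0$ and $p$ has at least two zero coordinates, then $v_m=\bot$. In the remaining case, $p_m\neq0$ and $p$ has a single zero coordinate $p_a$. The site then lies in the block $\sigma(y_{\e_a})$. By \eqref{eq:block} and \eqref{eq:match}, $v_m=\pi_a^+(z_m(p_m))$, where $(z_1,z_2)$ is the wiring of $y_0$. In all cases the tile is determined by $y_0$.
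\end{proof}

\subsection{Uniformity}

\begin{lemma}\label{lem:multiset}
Let $(z_1,z_2)$ be the wiring of $t=(P,v_1,v_2)\in\tau$. The multiset of the triples
\[
\bigl(g(i,j),z_1(i),z_2(j)\bigr),\qquad (i,j)\in\Z_N^2,
\]
depends only on $P$.
\end{lemma}

\begin{proof}
We first show that the multiset of the values $z_m(i)$, for $i\in\Z_N$, depends only on $P$. This is clear for the lines $0$, $1$, $N-1$, for the spare lines and for those of kind $\kA$. As $\phi$ ranges over all maps $U\to D$, the value $\phi(u)$ is equal to each element of $D$ exactly $4^{|U|-1}$ times, whatever $u$. This settles the lines $B(1,\phi)$ and $B(2,\phi)$.

For the lines of kind $\kC_a$, the multiset of the $\psi_{a,c}(u_m)$, for $c\in K$, depends only on whether $w_a^-(u_m)=w_a^+(u_m)$. If $P_a\notin\{1,N-1\}$, this equality holds. Otherwise, one side is $v_m$ and the other is its image under $\pi_a^-$ or $\pi_a^+$. The equality then holds if and only if $v_m=\bot$, and by (R1) this is decided by $P$.

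It follows that the multiset of all the pairs $(z_1(i),z_2(j))$ depends only on $P$. We now show that the multiset of triples depends only on $P$ within each family of special crossings.
\begin{itemize}
\item On $\cA^2$, at the ports and at the spare crossings, each triple is itself a function of $P$.
\item Consider the code crossings for a given $m$. For every permutation $\alpha$ of $U$, the bijection $(\phi,\phi')\mapsto(\phi\circ\alpha,\phi'\circ\alpha)$ preserves their labels. So their multiset is the same for $u_m$ and for $\alpha(u_m)$, and it does not depend on $u_m$.
\item At a link, the label is fixed and the two lines carry the same element of $D$. For given $a$ and $m$, this element runs through the multiset of the $\psi_{a,c}(u_m)$, which depends only on $P$.
\item At the tests, the label is fixed, both lines have kind $\kB$, and all second bits are $0$. Consider the pairs of first bits at the two tests associated with $c$. They are $(1,0)$ and $(0,1)$ if $c=v_1$. They are $(0,0)$ and $(0,1)$, in some order, if $c\neq v_1$. Their multiset is thus constant.
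\end{itemize}
By subtraction, the multiset of the pairs $(z_1(i),z_2(j))$ at the other crossings depends only on $P$. These crossings all have the same label $D\times D$, which ends the proof.
\end{proof}

\begin{proposition}\label{prop:uniform}
The substitution $\sigma$ is uniform of order $4$.
\end{proposition}

\begin{proof}
We define four nested spaces of functions of $t=(P,v_1,v_2)\in\tau$:
\begin{itemize}
\item $\cF_0$ consists of the constants;
\item $\cF_1$ consists of the functions of $P$;
\item $\cF_2$ is spanned by $\cF_1$ and the functions of $(\gamma(P),v_1,v_2)$;
\item $\cF_3$ is spanned by $\cF_2$, the functions of $(P,v_1)$ and the functions of $(P,v_2)$.
\end{itemize}
We show that $S$ maps every function into $\cF_3$, and that $S\cF_i\subset\cF_{i-1}$ for $i=3,2,1$. The key fact, visible in \eqref{eq:table}, is that the value of each line of $\sigma(t)$ is a function of $P$ alone, of $u_1$ alone, or of $u_2$ alone.

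Let $f$ be arbitrary. By \eqref{eq:block}, for fixed $p$, the term $f(\sigma(t)_p)$ depends only on the values of two lines. If one of them is a function of $P$, this term is a function of $(P,v_1)$ or of $(P,v_2)$. Otherwise it is a function of $(u_1,u_2)$, that is, of $(\gamma(P),v_1,v_2)$. Hence $Sf\in\cF_3$.

Let $f$ be a function of $(P,v_m)$. For fixed $p$, the term $f(\sigma(t)_p)$ depends only on the value $z_m(p_m)$ of a single line. It thus belongs to $\cF_2$, and so does $Sf$.

Let $f$ be a function of $(\gamma(P),v_1,v_2)$, and fix $p_3,\dots,p_d$. The values $z_1(p_1)$ and $z_2(p_2)$ determine the kinds of $p_1$ and $p_2$. By \eqref{eq:block}, the term $f(\sigma(t)_p)$ is therefore a fixed function of the triple $(g(p_1,p_2),z_1(p_1),z_2(p_2))$. By Lemma~\ref{lem:multiset}, its sum over $(p_1,p_2)$ depends only on $P$. Hence $Sf\in\cF_1$.

Finally, if $f$ is a function of $P$, then $Sf$ is constant, since every position occurs once in each block. The inclusions follow by linearity, and $S^4f\in\cF_0$ for every $f$.
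\end{proof}

We can now prove the results stated in the introduction.

\begin{proof}[Proof of Theorems~\ref{theo:balance} and~\ref{theo:stable}]
By Propositions~\ref{prop:self} and~\ref{prop:uniform}, the tile set $\tau$ satisfies the assumptions of Section~\ref{sec:criterion} with $j=4$. We conclude by Proposition~\ref{prop:criterion}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:open}]
Let $\varphi$ be a Lipschitz function on $\tau^{\Z^d}$. Let $\varphi^{(i)}(x)$ be its value at the configuration that agrees with $x$ on $[-i,i]^d$ and is equal to a fixed tile elsewhere. Set $\varphi_0=\varphi^{(0)}$ and $\varphi_i=\varphi^{(i)}-\varphi^{(i-1)}$ for $i\geq1$. Then $\varphi=\sum_i\varphi_i$, with $\|\varphi_0\|_\infty\leq\|\varphi\|_\infty$ and $\|\varphi_i\|_\infty\leq\theta^i\operatorname{Lip}(\varphi)$ for $i\geq1$. A translate of $\varphi_i$ has range $2i+1$, and it has the same integral as $\varphi_i$ against every invariant measure. Since $\sum_i(2i+1)^d\theta^i<\infty$, Theorem~\ref{theo:stable} shows that $\mu$ is the unique ground state of $h+\varphi$ as soon as the Lipschitz norm of $\varphi$ is small enough. The support of $\mu$ is $X_\tau$, which contains no periodic point.
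\end{proof}

\subsection{Examples}\label{subsec:examples}

\begin{example}[Pair interactions]
Consider a translation-invariant perturbation made of a chemical potential and of pair interactions between the sites $z$ and $z+n$, bounded respectively by $\epsilon$ and by $\epsilon|n|^{-s}$. Grouping the pairs according to $r=|n|_\infty+1$ gives $\|f_r\|_\infty=O(\epsilon r^{d-1-s})$. Theorem~\ref{theo:stable} thus applies for $s>2d$ and $\epsilon$ small. In the plane, this covers tails decaying like $|n|^{-6}$.
\end{example}

\begin{example}[Optimality of the weight]\label{ex:sharp}
Let $r\geq2$, and let $f_r(x)=-3d\,r^{-d}$ if $x$ has a mismatch inside $[0,r)^d$, and $f_r(x)=0$ otherwise. Take an element of $X_\tau$, and replace its tile at each site of $r\Z^d$ by a tile having another position. Every cube of side $r$ now contains a mismatch, and the density of mismatches is at most $2d\,r^{-d}$. An invariant measure $\nu$ on the orbit closure of this configuration therefore satisfies
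\[
\nu(h+f_r)\leq-d\,r^{-d}<0=\mu(h+f_r).
\]
So $\mu$ is not a ground state of $h+f_r$. If $w(r)=o(r^d)$, then $w(r)\|f_r\|_\infty$ tends to $0$, and Theorem~\ref{theo:stable} fails for the weight $w$.
\end{example}

\begin{remark}
By Lemma~\ref{lem:sum}, all pattern frequencies of $X_\tau$ belong to $\Z[1/N]$. Our method does not produce balanced matching rules with irrational frequencies. We have also made no attempt to keep the tile set small, and our results concern zero temperature only.
\end{remark}

\end{document}
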